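# The central charge is an invariant of local operator algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** The modular flow of an interval in a conformal field theory is, up to an inner cocycle, a product of two commuting flows, one at each endpoint. We show that each of them rescales the modular weight at the rate $\pi(c_L-c_R)/12$. It follows that a theory with $c_L\ne c_R$ has no exact lattice regularization. The same mechanism gives a real-valued chiral central charge for all bosonic two-dimensional invertible phases in the sense of Jones, Sopenko and Thorngren. It also shows that free-fermion states with different Chern numbers remain in different phases under interactions, and it disproves the Douglas–Henriques periodicity conjecture.

## 1. Introduction

Bytsko and Schomerus [BS], following Alekseev, Faddeev, Semenov-Tian-Shansky and Volkov, regularize each chiral half of the WZNW model by an algebra of lattice currents in which neighbouring currents need not commute. This programme raises two basic questions. Can a lattice algebra reproduce the local observables of a chiral theory? Can the central charge be recovered from local algebras known only down to a fixed length scale, with no state and no Hamiltonian? We answer the first question negatively and the second positively.

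### Definitions

A *net* assigns to each bounded interval $I\subset\mathbb R$ a von Neumann algebra $\mathcal A(I)$ with separable predual. The inclusions are unital and normal, and algebras beyond some fixed distance commute. The net is *additive* if, for some $r$, we have $\mathcal A(I\cup J)=\mathcal A(I)\vee\mathcal A(J)$ whenever $|I\cap J|\ge r$.

An *equivalence of spread $r$*, written $\mathcal A\simeq\mathcal B$, is a locally normal $*$-isomorphism $\Phi:\bigcup\mathcal A(I)\to\bigcup\mathcal B(I)$ with
$$\Phi(\mathcal A(I))\subset\mathcal B(I^{+r}),\qquad \Phi^{-1}(\mathcal B(I))\subset\mathcal A(I^{+r}).$$
Here $I^{+r}$ is the $r$-neighbourhood of $I$.

Let $\mathcal L$ be the spin chain with $B(\ell^2)$ at each integer. Nets are *stably equivalent* if $\mathcal A\otimes\mathcal L\simeq\mathcal B\otimes\mathcal L$. A net is *invertible* if $\mathcal A\otimes\mathcal B\simeq\mathcal L$ for some $\mathcal B$. Stable classes of invertible nets form the Brauer group $\mathrm{Br}(\mathbb Z)$ of [JST].

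A *lattice algebra* is a net of finite-dimensional algebras generated by subalgebras attached to the integers. Nearby generators may obey arbitrary exchange relations, as in [BS].

"CFT" is defined in Section 3. It includes every conformal net, bosonic or fermionic, rational or not. We write $c=c_L-c_R$.

### The best previous results

* Physical arguments that $c\neq0$ obstructs a lattice regularization are given in [KS, HOW].
* Jones, Sopenko and Thorngren [JST] prove that diagonal rational CFTs are equivalent to $\mathcal L$ and that holomorphic nets are invertible. They identify $\mathrm{Br}(\mathbb Z)$ with the groups of invertible phases and of quantum cellular automata on $\mathbb Z^2$, allowing infinite-dimensional sites. They obtain non-triviality for the Majorana net and for holomorphic nets with $3\nmid c$, and announce it for all holomorphic nets with $c\neq0$. They conjecture that a field theory is equivalent to a spin system exactly when its gravitational anomaly vanishes.
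* Sopenko [S1] proves that the Chern number of free fermions is an invariant of interacting phases modulo $48$. In [S2] he defines a refined index which conjecturally determines $c$.
* Douglas and Henriques [DH] conjecture that the free fermion nets $\mathrm{Fer}(n)$ and $\mathrm{Fer}(n+576)$ are equivalent in the 3-category of conformal nets. They prove that any period is divisible by $24$.

### New results

**Theorem A.** A CFT with $c\ne0$ is not stably equivalent to a spin chain.

**Theorem B.** Let $\mathcal A=\mathcal A_L\otimes\overline{\mathcal A_R}$, where $\mathcal A_L,\mathcal A_R$ are completely rational local conformal nets, possibly trivial, and the bar denotes the mirror image. Every bosonic CFT stably equivalent to $\mathcal A$ has the same $c$. If $\mathcal A$ is stably equivalent to a lattice algebra, then $c=0$.

Chiral WZNW nets are completely rational [Xu, Te]. So no choice of exchange relations makes a lattice algebra stably equivalent to a chiral half of the WZNW model.

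**Theorem C.** There is a canonical homomorphism $c:\mathrm{Br}(\mathbb Z)\to\mathbb R$ which equals the central charge on holomorphic conformal nets.

Thus every bosonic invertible phase and cellular automaton on $\mathbb Z^2$ in the sense of [JST] has a real chiral central charge, with no assumption of conformal symmetry. The $E_8$ class has infinite order.

**Theorem D.** Consider two pure quasi-free fermion states on $\mathbb Z^2$ whose two-point functions decay faster than any power. If they lie in the same interacting phase in the sense of [S1], with no symmetry other than fermion parity, then their Chern numbers are equal.

**Theorem E.** For $n>0$, $\mathrm{Fer}(n)$ is not equivalent to $\mathrm{Fer}(0)$ in the sense of [DH]. In particular, their periodicity conjecture is false.

Theorems A and B concern exact equivalence. They do not exclude weaker scaling limits in which extra modes decouple. We do not prove that the homomorphism in Theorem C is injective or has discrete image.

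Our invariant is motivated by Kitaev's edge energy current [Ki], the modular commutator [KSKA] and the entanglement anomaly [IW]. Permutation defects were used to study invertible phases in [S1].

**Conventions.** Weights are faithful, normal and semifinite. A *flow* is a continuous one-parameter automorphism group. "Fixes" means pointwise and "preserves" means globally. Sections 4 and 5 are bosonic. Elsewhere algebras may be $\mathbb Z/2$-graded. In that case tensor products and locality are graded, and flows, weights and equivalences are even.

## 2. Split modular flows

We use the standard properties of the Connes cocycle $(D\psi:D\phi)_t$ [Ta, Ch. VIII]. In particular, every continuous unitary $\sigma^\phi$-cocycle is $(D\psi:D\phi)_t$ for a unique weight $\psi$.

**Definition.** A *split modular flow* with *anomaly* $\kappa\in\mathbb R$ on a von Neumann algebra $M$ consists of a weight $\psi$ and commuting flows $\alpha,\beta$ with
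$$\alpha_t\beta_t=\sigma^\psi_t,\qquad \psi\circ\alpha_s=e^{-\kappa s}\psi .$$

Then $\psi\circ\beta_s=e^{\kappa s}\psi$. On a factor, the second condition holds automatically for some $\kappa$. Indeed $\psi\circ\alpha_s$ has the same modular flow as $\psi$, so it is a multiple of $\psi$. The multiple is measurable and multiplicative in $s$.

Let $\phi$ be a faithful normal state and put $w_t=(D\psi:D\phi)_t$. Covariance gives $(D\psi\circ\alpha_s^{-1}:D\phi\circ\alpha_s^{-1})_t=\alpha_s(w_t)$. By the chain rule,
$$(D\phi\circ\alpha_s^{-1}:D\phi)_t=e^{i\kappa st}\,\alpha_s(w_t)^*w_t.\tag{1}$$

**Lemma 1.** Let $(\psi,\alpha,\beta)$ be a split modular flow on a factor $M=M_1\otimes M_2$. If $\alpha$ fixes $M_2$ and $\beta$ fixes $M_1$, then $\kappa=0$.

*Proof.* Each $M_i$ is the graded relative commutant of the other, so both flows preserve both. Take an even faithful normal product state $\phi=\phi_1\otimes\phi_2$, with modular flow $\sigma^1\otimes\sigma^2$. Then $\operatorname{Ad}w_t$ restricts to $\alpha_t\sigma^1_{-t}$ on $M_1$.

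Choose a homogeneous $y\in M_2$ with $v=(\mathrm{id}\otimes\phi_2)(w_ty)\ne0$. If $\Theta$ denotes the grading, then
$$vx=\alpha_t\sigma^1_{-t}\Theta^{|y|}(x)\,v\qquad(x\in M_1).$$
So $v^*v$ and $vv^*$ are even and central in $M_1$, hence scalar. After rescaling, $v$ is a homogeneous unitary and $\alpha_t=\operatorname{Ad}v\circ\Theta^{|y|}\sigma^1_t$ on $M_1$.

Applying this at $t/2$ and squaring gives an even unitary $a\in M_1$ with $\alpha_t=\operatorname{Ad}a\circ(\sigma^1_t\otimes\mathrm{id})$ on $M$. There is a similar $b\in M_2$ for $\beta_t$, and $w_t$ is a scalar multiple of $ab$.

Now put $s=t$ in (1). Since $\phi\circ\alpha_t^{-1}=\phi\circ\operatorname{Ad}a^*$, the left side is $a\sigma^1_t(a^*)$. The right side is
$$e^{i\kappa t^2}\alpha_t(a^*)a=e^{i\kappa t^2}a\sigma^1_t(a^*).$$
Hence $e^{i\kappa t^2}=1$ for all $t$. ∎

## 3. The anomaly of a conformal field theory

Write smooth real vector fields on $S^1=\mathbb R\cup\{\infty\}$ as functions of $x\in\mathbb R$. For $I=(a,b)$ put
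$$d_I(x)=2\pi\frac{(x-a)(b-x)}{b-a}.$$

By a *CFT* we mean a net of factors on a Hilbert space, additive for all overlapping open intervals, with the following data. There is an even unit vector $\Omega$, cyclic and separating for each $\mathcal A(I)$, with vector state $\omega$. There is a linear map $f\mapsto T(f)$ from vector fields to even operators. These are essentially self-adjoint on a common domain $\mathcal D\ni\Omega$ that is invariant under all $e^{iT(f)}$. We require:

* **(T1)** $e^{iT(f)}$ lies in $\mathcal A(I)$ if $\operatorname{supp}f\subset I$. It commutes with $\mathcal A(I)$ if $f$ vanishes near $\bar I$. It normalizes $\mathcal A(I)$ if $f$ vanishes at the endpoints of $I$.
* **(T2)** The modular flow of $\omega$ on $\mathcal A(I)$ is $\operatorname{Ad}e^{-itT(d_I)}$.
* **(T3)** For $f,h\in C_c^\infty(\mathbb R)$,
$$\frac{d}{ds}\Big|_{s=0}\omega\big(e^{isT(f)}T(h)e^{-isT(f)}\big)=-\frac{c}{24\pi}\int f'''h\,dx .$$

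These are diffeomorphism covariance, the Bisognano–Wichmann property and the Schwinger term. They hold for every local or Fermi conformal net, with $c$ its central charge [GF, CKL, FH]. They pass to mirror images, which reverse the sign of $c$, and to tensor products, which add it. For a two-dimensional theory, $T$ is the energy density at time zero and $c=c_L-c_R$.

Fix $I=(a,b)$, and write $d=d_I$ and $M=\mathcal A(I)$. Choose $f$ and $g$ supported in small disjoint neighbourhoods of $a$ and $b$, with $f=d$ near $a$ and $g=d$ near $b$. Put
$$V_t=e^{-itT(f)},\quad W_t=e^{-itT(g)},\quad \alpha_t=\operatorname{Ad}V_t|_M,\quad \beta_t=\operatorname{Ad}W_t|_M .$$
By (T1), $V$ and $W$ commute and normalize $M$.

**Proposition 2.** There is a weight $\psi$ such that $(\psi,\alpha,\beta)$ is a split modular flow on $M$. Its anomaly is $\kappa=\pi c/12$.

*Proof.* Write $d=f+g+h+k$, with $h$ compactly supported in $I$ and $k$ vanishing near $\bar I$. Put
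$$w_t=e^{-itT(d-h)}e^{itT(d)}.$$
By Trotter's formula and (T2), $w_t$ is the strong limit of the products $\prod_{j=0}^{n-1}\sigma^\omega_{jt/n}(e^{itT(h)/n})$. So $w_t\in M$. It is an even $\sigma^\omega$-cocycle, and we define $\psi$ by $(D\psi:D\omega)_t=w_t$.

Then $\sigma_t^\psi=\operatorname{Ad}e^{-itT(f+g+k)}$. Since $e^{itT(k)}$ commutes with $M$, Trotter's formula gives $\sigma^\psi_t=\alpha_t\beta_t$. As $M$ is a factor, this is a split modular flow.

We find $\kappa$ from positivity of relative entropy, as in the usual proof of the first law of entanglement. Let $\omega_s=\omega\circ\alpha_s^{-1}$, and let $\Delta_s$ be the relative modular operator of $\omega_s$ and $\omega$. By (1),
$$\Delta_s^{it}\Omega=(D\omega_s:D\omega)_t\Omega=e^{i\kappa st}V_sw_t^*V_s^*w_t\Omega .$$
For $\xi\in\mathcal D$, the vectors $w_t\xi$ and $w_t^*\xi$ are norm differentiable at $t=0$, with derivatives $iT(h)\xi$ and $-iT(h)\xi$. Hence $\Omega$ lies in the domain of $\log\Delta_s$, and
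$$\langle\Omega,\log\Delta_s\,\Omega\rangle=\kappa s-\omega(V_sT(h)V_s^*)+\omega(T(h)).\tag{2}$$

We have $\|\Delta_s^{1/2}\Omega\|^2=\omega_s(1)=1$. By Jensen's inequality, (2) is nonpositive for every real $s$. It vanishes at $s=0$, so its derivative there is zero. By (T3),
$$\kappa=\frac{c}{24\pi}\int f'''h\,dx=\frac{c}{24\pi}\int_a^b f'''(d-f)\,dx .$$
Finally, $d'''=0$, $f(a)=d(a)=0$ and $f'(a)=d'(a)=2\pi$. Therefore
$$\int_a^b f'''d=\big[f''d-f'd'+fd''\big]_a^b=4\pi^2,\qquad \int_a^b f'''f=\big[f''f-\tfrac12f'^2\big]_a^b=2\pi^2 .$$
This gives $\kappa=\pi c/12$. ∎

**Proof of Theorem A.** Suppose an equivalence of spread $r>0$ identifies $\mathcal S=\mathcal A\otimes\mathcal L$ with a spin chain $\mathcal L'$. Put
$$M_1=\mathcal S(-5r,-r)\vee\mathcal L'((-3r,0]),\qquad M_2=\mathcal L'((0,3r))\vee\mathcal S(r,5r).$$
These algebras lie in the left and right halves of $\mathcal L'$, so they generate their spatial tensor product. We also have
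$$\mathcal S(-2r,2r)\subset\mathcal L'(-3r,3r)\subset\mathcal S(-4r,4r).$$
By additivity, $M_1\otimes M_2=\mathcal S(I)$ for $I=(-5r,5r)$.

By Proposition 2, $\mathcal S(I)=\mathcal A(I)\otimes\mathcal L(I)$ carries the split modular flow $(\psi\otimes\mathrm{Tr},\alpha\otimes\mathrm{id},\beta\otimes\mathrm{id})$, with anomaly $\pi c/12$. The first flow fixes $M_2\subset\mathcal S(-2r,5r)$, and the second fixes $M_1\subset\mathcal S(-5r,2r)$. Lemma 1 gives $c=0$. ∎

This proof uses the equivalence only on an interval of length $O(r)$.

## 4. Invariance of the anomaly

Let $\mathcal A$ be an additive net. A *probe of depth $n$* consists of von Neumann algebras $P\subset\mathcal A(-m,-n)$ and $Q\subset\mathcal A(n,m)$, for some $m$, and a split modular flow on
$$M=P\vee N\vee Q,\qquad N=\mathcal A(-2n,2n).$$
We require that:

* $M$ has finite-dimensional centre;
* $\alpha$ preserves $P$ and fixes $N\vee Q$;
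* $\beta$ preserves $Q$ and fixes $P\vee N$.

We say that $\mathcal A$ *admits* $\kappa$ if it has probes with anomaly $\kappa$ of arbitrarily large depth.

Suppose an equivalence of spread $r$ identifies $\mathcal A$ with an additive net $\mathcal B$. Take $r$ to be an additivity constant as well. A probe of depth $n$ for $\mathcal A$ is then a probe of depth $k$ for $\mathcal B$ whenever $3r\le k\le n-r$. One only has to replace $P$ and $Q$ by
$$P\vee\mathcal A(-2n,-k-r)\quad\text{and}\quad Q\vee\mathcal A(k+r,2n).$$
Hence equivalent additive nets admit the same numbers. Taking $\mathcal B=\mathcal A$ lets us lower the depth of a probe. It follows that admitted numbers add under tensor products.

Lattice algebras and $\mathcal L$ admit $0$: take $P=Q=\mathbb C$, a trace and trivial flows. A CFT admits $\pi c/12$: apply Proposition 2 to $(-3n,3n)$, with $P=\mathcal A(-3n,-n)$ and $Q=\mathcal A(n,3n)$.

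To compare two probes we will exchange their right halves.

**Definition.** A *seam* for $\mathcal A$ is a pair of unital endomorphisms $\rho,\bar\rho$ of $\bigcup_I\mathcal A(I)^{\otimes2}$ with the following properties.

1. For all large $n$, both restrict to normal endomorphisms of $\mathcal A(-n,n)^{\otimes2}$. Both are the identity to the left of $-n$ and the tensor flip to the right of $n$.
2. There are local isometries $R,\bar R$ and a number $\lambda>0$ with
$$Rx=\bar\rho\rho(x)R,\qquad \bar Rx=\rho\bar\rho(x)\bar R,\qquad \bar R^*\rho(R)=R^*\bar\rho(\bar R)=\lambda .$$

Müger [Mü] proves that a completely rational net with a finite symmetry group $G$ has, for each $g\in G$, a $g$-localized endomorphism with a conjugate. Here $g$-localized means equal to the identity on the far left and to $g$ on the far right. Applied to the flip on $\mathcal A\otimes\mathcal A$, this gives a seam for every completely rational net; see also [LX]. Composing with the flip gives a seam for the mirror image. Seams pass to tensor products, and $\mathcal L$ has an obvious one.

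**Proposition 3.** If $\mathcal A$ has a seam, all probes of sufficiently large depth have the same anomaly.

*Proof.* Take two probes, with data $P_i,Q_i,\psi_i,\alpha^i,\beta^i,\kappa_i$. We may assume that they have a common large depth, so that $R,\bar R\in N\otimes N$. Put
$$M_{ij}=P_i\vee N\vee Q_j,\qquad X=M_{11}\otimes M_{22},\qquad Y=M_{12}\otimes M_{21}.$$
Checking generators shows that $\rho(X)\subset Y$ and $\bar\rho(Y)\subset X$.

*Step 1: finite index.* The map $\varphi(y)=R^*\bar\rho(y)R$ is a left inverse of $\rho$. So $E=\rho\varphi$ is a normal conditional expectation of $Y$ onto $\rho(X)$. The conjugate equations give
$$y=\lambda^{-2}E(y\bar R^*)\bar R,\qquad E(y^*y)\ge\lambda^2y^*y .\tag{3}$$
For the inequality, use $\rho\bar\rho(y^*y)\ge\bar Ry^*y\bar R^*$. The same statements hold with $\rho$ and $\bar\rho$ exchanged.

The expectation $E$ maps $\rho(X)'\cap Y$ into the finite-dimensional centre of $\rho(X)$. By (3), this relative commutant has a state bounded below on nonzero projections, so it is finite-dimensional. Composing three expectations shows likewise that $\rho\bar\rho\rho(X)'\cap Y$ is finite-dimensional.

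*Step 2: transport of the flows.* On $X$, the weight $\psi_1\otimes\psi_2$ and the flows
$$a_t=\alpha^1_t\otimes\beta^2_t,\qquad b_t=\beta^1_t\otimes\alpha^2_t$$
form a split modular flow with anomaly $\kappa_1-\kappa_2$.

The algebra $\bar\rho(Y)$ is generated by $P_1\otimes P_2$, $Q_1\otimes Q_2$ and $\bar\rho(N\otimes N)$. Both flows therefore preserve it. Define commuting flows $A=\bar\rho^{-1}a\bar\rho$ and $B=\bar\rho^{-1}b\bar\rho$ on $Y$. On generators one checks that
$$A\text{ fixes }1\otimes M_{21},\qquad B\text{ fixes }M_{12}\otimes1,\qquad A\rho=\rho a,\qquad B\rho=\rho b .$$
Since $a$ and $b$ fix $R$, we also have $\varphi A=a\varphi$ and $\varphi B=b\varphi$.

The weight $\Psi=(\psi_1\otimes\psi_2)\circ\varphi$ on $Y$ is thus scaled by $A_s$ and $B_s$, with factors $e^{-(\kappa_1-\kappa_2)s}$ and $e^{(\kappa_1-\kappa_2)s}$. So its modular flow commutes with $A$ and $B$. Since $\Psi=\Psi\circ E$, this modular flow agrees with $A_tB_t$ on $\rho(X)$. Hence $\theta_t=A_tB_t\sigma^\Psi_{-t}$ is a flow fixing $\rho(X)$.

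*Step 3: removing $\theta$.* The element $\theta_t(\bar R)\bar R^*$ lies in the finite-dimensional algebra $\rho\bar\rho\rho(X)'\cap Y$. So $\theta_t(\bar R)$ is norm continuous in $t$, and (3) gives $\|\theta_t-\mathrm{id}\|\to0$ as $t\to0$. By the Kadison–Sakai theorem, $\theta_t=\operatorname{Ad}e^{ith}$ for a self-adjoint $h\in\rho(X)'\cap Y$.

The flows $A,B,\sigma^\Psi$ commute with $\theta$. On the finite-dimensional algebra $\rho(X)'\cap Y$ they generate a relatively compact group. Averaging over its closure, we may assume that all three fix $h$.

Then $(\Psi(e^h\,\cdot\,),A,B)$ is a split modular flow on $Y$ with anomaly $\kappa_1-\kappa_2$. The centre of $Y$ is finite-dimensional, so the flows fix it. Cutting by a minimal central projection and applying Lemma 1 gives $\kappa_1=\kappa_2$. ∎

**Proof of Theorem B.** The net $\mathcal A\otimes\mathcal L$ has a seam, so it admits only the number $\pi c/12$. If $\mathcal A$ is stably equivalent to a CFT with constant $c'$, this net also admits $\pi c'/12$. If $\mathcal A$ is stably equivalent to a lattice algebra, it also admits $0$. ∎

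## 5. The central charge of an invertible net

Let $\mathcal A\otimes\mathcal B\simeq\mathcal L$. We construct an additive net $\mathcal S\simeq\mathcal A\otimes\mathcal L$ with a seam and with probes of all large depths.

**Step 1: a factorial representative.** We use an Eilenberg swindle. Take copies $\mathcal A_j,\mathcal B_j$ for $j\in\mathbb Z$. Identify $\mathcal A_j\otimes\mathcal B_j$ with a spin chain $\mathcal L_j$, and $\mathcal B_j\otimes\mathcal A_{j+1}$ with a spin chain $\mathcal L'_j$.

Represent all the $\mathcal L'_j$ together irreducibly, using a pure normal state at each site. This also represents all the $\mathcal L_j$ together irreducibly. Put
$$\mathcal R(I)=\bigvee_{j\ge0}\mathcal L_j(I).$$
A central element of $\mathcal R(I)$ commutes with every site of every $\mathcal L_j$, so $\mathcal R(I)$ is a factor. Up to bounded spread, $\mathcal R(I)$ equals $\mathcal A_0(I)\otimes\bigvee_{j\ge0}\mathcal L'_j(I)$. Hence $\mathcal R\simeq\mathcal A\otimes\mathcal L$.

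Set $\mathcal S=\mathcal R\otimes\mathcal L\simeq\mathcal A\otimes\mathcal L$. This is a net of factors generated by mutually commuting site algebras, each with a tensor factor $B(\ell^2)$.

**Step 2: a seam.** Call a self-equivalence $\gamma$ of a net *truncatable* if some self-equivalence equals the identity on the far left and $\gamma$ on the far right. This property is preserved by composition, by tensoring with an identity, and by conjugation with equivalences.

Every self-equivalence $\gamma$ of $\mathcal L$ is truncatable, by the argument of [GNVW]. If $\gamma$ has integer spread $r$, splitting off type I factors gives
$$\gamma(\mathcal L_{<0})=\mathcal L_{<-r}\otimes G_-,\qquad \gamma(\mathcal L_{\ge0})=G_+\otimes\mathcal L_{\ge r},\qquad G_-\otimes G_+=\mathcal L([-r,r)).$$
So $G_-$ is a type I factor. To truncate $\gamma$, use the identity on $\mathcal L_{<-r-1}$, use $\gamma$ on $\mathcal L_{\ge0}$, and use any isomorphism $\mathcal L([-r-1,0))\to\mathcal L(\{-r-1\})\otimes G_-$ in between.

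The flip on $(\mathcal A\otimes\mathcal L)^{\otimes2}$ is the product of the flip on $\mathcal L^{\otimes2}$ and the flip on $\mathcal A^{\otimes2}$. The first is truncatable. After substituting $\mathcal L\simeq\mathcal B\otimes\mathcal A$, the second is a self-equivalence of $(\mathcal A\otimes\mathcal B)^{\otimes2}\simeq\mathcal L$ tensored with an identity. So it is truncatable too.

Let $\rho$ be the resulting truncation of the flip on $\mathcal S^{\otimes2}$. Since $\mathcal S$ is generated by its sites, $\rho$ preserves $\mathcal S(-n,n)^{\otimes2}$ for large $n$. Thus $(\rho,\rho^{-1})$ is a seam, with $R=\bar R=1$.

**Step 3: the algebra of the probe.** Fix an equivalence $\mathcal S\otimes\mathcal B\simeq\mathcal L$ of spread $r$. It yields the following duality.

> If a local element $x$ of $\mathcal S$ commutes with all sites outside a finite set $Z$, then $x$ lies in the algebra generated by the sites within $2r$ of $Z$.

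Indeed, $x\otimes1$ commutes with the sites of $\mathcal L$ farther than $r$ from $Z$. It therefore lies in the tensor product of the remaining ones.

Take an integer $n$ much larger than $r$ and the size of the seam, and put $N=\mathcal S(-2n,2n)$. Let $P$ consist of the local elements commuting with all sites outside $[-3n,-2n]$. Define $Q$ in the same way from $[2n,3n]$, and put $M=P\vee N\vee Q$.

By duality, $P\subset S_-$ and $Q\subset S_+$, where $S_\pm$ are the algebras of the $2r$-neighbourhoods of these two intervals. The algebras $P,Q,M$ are factors, since a central element of any of them commutes with every site. They are infinite, since they contain $B(\ell^2)$.

The algebras $S_-$ and $S_+$ sit in disjoint parts of $\mathcal L$, so they generate $S_-\otimes S_+$. By duality, an element of $N'\cap M$ lies in $S_-\otimes S_+$, and its left and right slices lie in $P$ and $Q$. The slice map theorem gives
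$$X:=N'\cap M=P\otimes Q .$$

For $J=(-2n-2r,2n+2r)$ we have
$$N\otimes1\subset\mathcal L(-2n-r,2n+r)\subset\mathcal S(J)\otimes\mathcal B(J).$$
Embed $\mathcal B(J)$ in the factor $B(\ell^2)$ at the site $3n$. This produces a type I factor $F$ with $N\subset F\subset M$.

Let $\psi_0$ be the tensor product of the trace on $F$ with a faithful normal state on $F'\cap M$. Its modular flow $\sigma$ fixes $N$, and so preserves $X$.

**Step 4: each $\sigma_t$ splits.** The automorphism $\rho$ preserves $M\otimes M$. On $X\otimes X$ it is the exchange $\tau$ of the two copies of $Q$.

Both $\sigma\otimes\sigma$ and its conjugate by $\rho$ are modular flows fixing $N\otimes N$. So their Connes cocycle lies in $X\otimes X$. Thus, for $\theta=\sigma_t|_X$, there is a unitary $v\in X\otimes X$ with
$$\operatorname{Ad}v\circ(\theta\otimes\theta)=\tau(\theta\otimes\theta)\tau .$$

Represent $X$ on $H=L^2(P)\otimes L^2(Q)$, with commutant $P^\circ\otimes Q^\circ$. The algebras $W_P=\theta(P)\vee P^\circ$ and $W_Q=\theta(Q)\vee Q^\circ$ commute and generate $B(H)$.

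Let $\Sigma$ exchange the two copies of $L^2(Q)$ in $H\otimes H$, and put $U=\Sigma v$. Then $\operatorname{Ad}U\circ(\theta\otimes\theta)=(\theta\otimes\theta)\circ\tau$. Also $\operatorname{Ad}U=\operatorname{Ad}\Sigma$ on $X'\otimes X'$. Consequently
$$U(xy\otimes1)U^*=x\otimes y\qquad(x\in W_P,\ y\in W_Q).$$
So $B(H)\cong W_P\otimes W_Q$, and both are type I factors. Write $H=H_1\otimes H_2$ accordingly.

On $H_1$, the commutant of $P^\circ$ is the infinite factor $\theta(P)$. Hence $H_1\cong L^2(P)$ as a $P^\circ$-module, and similarly $H_2\cong L^2(Q)$. The tensor product of these two unitaries commutes with $X'$, so it lies in $X$. It conjugates $\theta(P)$ to $P$ and $\theta(Q)$ to $Q$. We obtain
$$\operatorname{Ad}u_t\circ\sigma_t|_X=\alpha_t\otimes\beta_t,\qquad u_t\in U(X),\ \alpha_t\in\operatorname{Aut}P,\ \beta_t\in\operatorname{Aut}Q.\tag{4}$$

**Step 5: passing to flows.** The natural map $U(X)\rtimes(\operatorname{Aut}P\times\operatorname{Aut}Q)\to\operatorname{Aut}X$ is a continuous homomorphism of Polish groups. It therefore has a Borel section over its image, and we may take the data in (4) to be Borel in $t$.

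A tensor product of automorphisms of factors is inner only if both are inner. So $\alpha$ and $\beta$ are homomorphisms modulo inner automorphisms.

By Sutherland's theorem [Su], such a Borel family on an infinite factor can be corrected by inner automorphisms to a flow, provided its obstruction in the Borel cohomology group $H^3(\mathbb R,\mathbb T)$ vanishes. Moreover $H^3(\mathbb R,\mathbb T)=H^2(\mathbb R,\mathbb T)=0$ [Wi]. We may thus assume that $\alpha$ and $\beta$ are flows.

Now $u_s\sigma_s(u_t)u_{s+t}^*$ is a scalar Borel 2-cocycle. After changing phases, $u$ is a Borel $\sigma$-cocycle, and hence a continuous one. Define $\psi$ by $(D\psi:D\psi_0)_t=u_t$. Then $\sigma^\psi$ fixes $N$, equals $\alpha$ on $P$, and equals $\beta$ on $Q$.

The flow $\rho^{-1}(\sigma^\psi_t\otimes\mathrm{id})\rho$ equals $\alpha_t$ on $P\otimes1$ and fixes $(N\vee Q)\otimes1$. Its restriction to $M\otimes1$ therefore extends $\alpha$ to a flow on $M$. Extend $\beta$ by $\beta_t=\alpha_{-t}\sigma_t^\psi$. The two flows commute on generators and $M$ is a factor, so we have a probe of depth $n$.

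**Proof of Theorem C.** By Steps 2–5 and Proposition 3, $\mathcal S$ admits exactly one number $\kappa$. Define $c(\mathcal A)=12\kappa/\pi$.

Every additive net equivalent to $\mathcal A\otimes\mathcal L$ admits this number and no other. So $c(\mathcal A)$ is independent of all choices and depends only on the stable class. It is additive under tensor products. By Proposition 2, it is the central charge when $\mathcal A$ is a holomorphic conformal net. ∎

## 6. Chern numbers survive interactions

Let $z$ be a unitary and $q$ a projection on a separable Hilbert space $K$. Let $\pi_q$ be the Fock representation of $\mathrm{CAR}(K)$ defined by $q$. These data give a net on the circle,
$$\mathcal R_q(I)=\pi_q\big(\mathrm{CAR}(1_I(z)K)\big)''.$$
Direct sums of data give tensor products of nets.

Write $S_2,S_4$ for the Schatten classes, and put $\delta_g=[g(z),\,\cdot\,]$. Let $\mathcal E$ consist of the bounded operators $x$ with
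$$\delta_g(x)\in S_4,\qquad\delta_g^2(x)\in S_2\qquad\text{for all }g\in C^\infty(S^1,\mathbb R).$$
By Hölder's inequality and the resolvent identity, $\mathcal E$ is a $*$-algebra closed under holomorphic functional calculus. It contains $z$ and all finite-rank operators. For $q\in\mathcal E$, let $\nu(q)$ be the Fredholm index of $qzq$ on $qK$. Then $\nu(1-q)=-\nu(q)$.

We need two examples.

* Let $K=L^2(S^1)$, let $z$ be the coordinate, and let $q$ be the Hardy projection. Then $q\in\mathcal E$ and $\nu(q)=-1$. The net is the complex chiral fermion [Wa], a CFT with $|c|=1$.
* Let $K=\ell^2(\mathbb Z^2;\mathbb C^m)$ and $z(x)=(x-o)/|x-o|$, where $o\notin\mathbb Z^2$. Let $p$ be a projection whose kernel decays faster than any power. Then $\mathcal R_p(I)$ is the algebra of a cone with apex $o$, and $\nu(p)$ is the Chern number, up to a sign convention [ASS].

In the second example $p\in\mathcal E$. To see this, expand $p$ as a rapidly convergent sum of shifts times multiplication operators. Use $|z(x)-z(y)|\le2|x-y|/|x-o|$ and $\sum_x|x-o|^{-4}<\infty$.

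Call a net on the circle *ultralocal* if it comes from a finite or countable graded tensor product of Hilbert spaces attached to points. Write $\mathcal R\approx\mathcal R'$ if the following holds for every $\varepsilon>0$. After tensoring with ultralocal nets, there is an even isomorphism between the algebras of all bounded operators which identifies the two nets with spread at most $\varepsilon$. This is an equivalence relation compatible with tensor products.

**Lemma 4.** If $q\in\mathcal E$ and $\nu(q)=0$, then $\mathcal R_q\approx\mathbb C$.

*Proof.* Put $y=qzq+(1-q)z(1-q)\in\mathcal E$. Then $y-z\in S_4$, and both blocks of $y$ have index zero. Correcting the polar part of $y$ by a finite-rank operator gives a unitary $u\in\mathcal E$ with $[u,q]=0$ and $u-z\in S_4$.

The relevant Schatten norms for the powers $u^n$ grow at most quadratically in $n$. Fourier series therefore give $f(u)\in\mathcal E$ and $f(u)-f(z)\in S_4$ for all smooth $f$.

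We claim that
$$1_I(u)\,1_J(z)\in S_2\quad\text{for arcs }I,J\text{ with disjoint closures.}\tag{5}$$
Choose real smooth $f,g$ with disjoint supports, equal to $1$ on $I$ and $J$ respectively. Let $\chi=1_{\operatorname{supp}g}(z)$. Then
$$f(u)^21_J(z)=\big(f(u)\chi\big)\big(f(u)1_J(z)\big)+f(u)(1-\chi)\,\delta_g^2(f(u))\,1_J(z).$$
The first term is a product of two operators in $S_4$, and the second lies in $S_2$. This proves (5).

Divide the circle into at least five equal half-open arcs $I_j$. Let $J_j$ be the half-open arc from the midpoint of $I_j$ to that of $I_{j+1}$. Put $e_j=1_{I_j}(u)$ and $d_j=1_{J_j}(z)$, and write $\equiv$ for equality modulo $S_2$.

By (5), $e_id_j\equiv0$ unless $i\in\{j,j+1\}$. For $j\ne k$, at most one term of $\sum_id_je_id_k=0$ can fail to lie in $S_2$, so none fails. Thus all the $e_i$ and $d_j$ commute modulo $S_2$.

A self-adjoint $x$ with $x^2\equiv x$ is congruent to its spectral projection for $(\tfrac12,\infty)$. So there are projections $a_j\le d_j$ with $a_j\equiv e_jd_j$. The projections
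$$e'_j=a_j+d_{j-1}-a_{j-1}$$
are mutually orthogonal and sum to $1$. They satisfy
$$e_j'\equiv e_j,\qquad e'_j\le d_{j-1}+d_j,\qquad d_j\le e'_j+e'_{j+1}.\tag{6}$$

Since $q$ commutes with each $e_j$, there are projections $q_j\le e_j'$ with $q\equiv\sum_jq_j$. Projections with Hilbert–Schmidt difference define equivalent Fock representations [PS]. Hence $\pi_q\cong\bigotimes_j\pi_{q_j}$.

Attach the $j$-th factor to the midpoint of $I_j$. By (6), this identifies $\mathcal R_q$ with an ultralocal net, and the spread tends to zero with the length of the arcs. ∎

**Proof of Theorem D.** In [S1], two states lie in the same phase if the following holds for every conical partition of the plane. After adding product states, they are related, up to unitary equivalence, by two layers of even automorphisms supported in the cones. States joined by a gapped path of interacting local Hamiltonians are related in this way [S1, NO, Og]. Taking fine partitions with apex $o$ shows that the cone nets of such states are related by $\approx$.

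A pure quasi-free state of Majorana fermions is given by a basis projection $p$, and its Chern number is that of $p$. Two copies of this state form the gauge-invariant state of complex fermions with the same projection. It therefore suffices to show that $\mathcal R_p\approx\mathcal R_{p'}$ implies $\nu(p)=\nu(p')$.

Suppose $k=\nu(p')-\nu(p)>0$. Let $\mathcal F$ be the net of $k$ complex chiral fermions, whose projection has index $-k$. Two applications of Lemma 4 give
$$\mathcal F\approx\mathcal F\otimes\mathcal R_{1-p}\otimes\mathcal R_p\approx\mathcal F\otimes\mathcal R_{1-p}\otimes\mathcal R_{p'}\approx\mathbb C .$$
Take the spread small and apply the proof of Theorem A inside a half circle. It gives $c(\mathcal F)=0$, whereas $|c(\mathcal F)|=k$. ∎

## 7. Free fermions are not periodic

**Proof of Theorem E.** Suppose that $\mathcal A=\mathrm{Fer}(n)$ is equivalent to the trivial net. By definition [DH, §6], there are then defects $D$ and $E$ between $\mathcal A$ and the trivial net whose composite is Morita equivalent to the identity defect of $\mathcal A$.

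We unpack this using [BDH]. Composition over the trivial net is the spatial tensor product. A Morita equivalence is a sector $H$ that is invertible under Connes fusion, so the algebras of its two half circles are each other's graded commutants. Place the composite defect at $\infty$. We obtain the following data.

1. The algebras $\mathcal A(J)$, for bounded $J\subset\mathbb R$, act normally and compatibly on the graded Hilbert space $H$.
2. The graded commutant of $M=\mathcal A(-1,1)$ is $M_1\otimes M_2$, where $M_1=D([-\infty,-1])$ and $M_2=E([1,\infty])$.
3. By locality, even operators near $-1$ commute with $M_2$, and even operators near $1$ commute with $M_1$.

Take $\psi,V,W$ from Proposition 2, and let $V$ and $W$ act on $H$. The unitary group $V_tW_t$ implements $\sigma^\psi_t$. By Connes' theorem on spatial derivatives [Co], there is a unique weight $\psi'$ on $M'$ with
$$(d\psi/d\psi')^{it}=V_tW_t ,$$
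and its modular flow is $\operatorname{Ad}(V_{-t}W_{-t})$. By uniqueness, $\psi'$ is even.

Conjugation by $V_s$ fixes $d\psi/d\psi'$, so it scales $\psi$ and $\psi'$ by the same factor. Hence $(\psi',\operatorname{Ad}V_{-t},\operatorname{Ad}W_{-t})$ is a split modular flow on the factor $M'$, with anomaly $-\pi c/12$.

The Klein twist identifies $M'$ with $M_1\otimes M_2$ and commutes with the even unitaries $V_t$ and $W_t$. By property 3, Lemma 1 applies and gives $c=0$. Since $c=n/2$, we conclude that $n=0$. ∎
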